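\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{trm}{Theorem}[section]
\newtheorem{pro}[trm]{Proposition}
\newtheorem{lmm}[trm]{Lemma}
\newtheorem{cor}[trm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Limit theorems for the Euclidean length of random walks\\ and the lattice point problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S_n$ be a sum of $n$ independent centered $\R^p$-valued random variables with identity covariance and bounded fourth moments. In 1945 Esseen showed, for identically distributed steps, that the distribution function of $\|S_n\|^2/n$ is within $O(n^{-p/(p+1)})$ of its $\chi^2$ limit. The true order is known to be $1/n$ for $p\ge5$. We prove that in every dimension the best exponent is exactly $(p-\theta_p)/2$, where $\theta_p$ is the exponent in the lattice point problem for ellipsoids. We improve Esseen's exponent in all the remaining dimensions $p=2,3,4$, and we find the optimal exponents in quadratic mean for all $p\geq 2$.

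The equivalence with the lattice point problem holds for every smooth convex body of positive curvature. It rests on a structure theorem: after a negligible smoothing, the law of $S_n$ is, up to a negligible error, a signed mixture of slowly varying distributions on lattices.
\end{abstract}

\section{Introduction}

We study how fast the length of a random walk approaches its limit law. Let $p\ge2$, and let $X_1,X_2,\ldots$ be independent $\R^p$-valued random variables with
\begin{equation}\label{mom}
\E X_k=0,\qquad \operatorname{Cov}(X_k)=I_p,\qquad \E\|X_k\|^4\le\beta .
\end{equation}
Put $S_n=X_1+\dots+X_n$ and $F_n(x)=\Pb(\|S_n\|^2\le nx)$. Then $F_n$ converges to the distribution function $\Phi_p$ of the $\chi^2$ law with $p$ degrees of freedom.

For radially symmetric steps, Voit \cite{Vo} and Grundmann \cite{Gr} proved central limit theorems for $\|S_n\|$ in which $p$ grows with $n$. One of the inputs of \cite{Vo} is a Berry--Esseen estimate for $F_n-\Phi_p$. Without symmetry, the true order of this difference is a classical question even for fixed $p$, and it has remained open in the smallest dimensions.

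Our answer is in terms of lattice points. For a convex body $K$ with $0$ in its interior, set
\[
P_K(\rho)=\#(\Z^p\cap\rho K)-\vol(\rho K).
\]
Let $\theta_p$ be the infimum of all $\theta$ such that $P_K(\rho)=O(\rho^\theta)$ as $\rho\to\infty$ for every ellipsoid $K$ with $0$ in its interior. The implied constant may depend on $K$.

\begin{trm}\label{main1}
Assume \eqref{mom} and let $\eps>0$. The constants $C$ below depend only on $p,\beta,\eps$.
\begin{itemize}
\item[(1)] We have
\[
\sup_x|F_n(x)-\Phi_p(x)|\le C n^{-(p-\theta_p)/2+\eps}.
\]
The exponent $(p-\theta_p)/2$ cannot be increased, even for identically distributed steps with finitely many values and a constant depending on their law.
\item[(2)] We have $\sup_x|F_n(x)-\Phi_p(x)|\le Cn^{-\alpha_p+\eps}$ with
\[
\alpha_2=\frac{285}{416}>\frac23,\qquad \alpha_3=\frac{243}{316}>\frac34,\qquad \alpha_p=1\quad(p\ge4).
\]
\item[(3)] In quadratic mean,
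\[
\Bigl(\int|F_n-\Phi_p|^2\,d\Phi_p\Bigr)^{1/2}\le
\begin{cases}Cn^{-3/4+\eps},&p=2,\\ Cn^{-1+\eps},&p\ge3,\end{cases}
\]
and the exponents $3/4$ and $1$ cannot be increased.
\end{itemize}
\end{trm}

For identically distributed steps, Esseen \cite{Es} obtained the rate $n^{-p/(p+1)}$ and noticed that it corresponds to Landau's estimate for lattice points in ellipsoids. The optimal rate $1/n$ was reached by Bentkus and G\"otze \cite{BG} for $p\ge9$, and by G\"otze and Zaitsev \cite{GZ} for $p\ge5$. These results run parallel to lattice point theorems such as \cite{Go}, and in their range they are sharper than ours by the factor $n^\eps$. For steps which take values in a lattice, the reduction to lattice point counting is classical; see Yarnold \cite{Ya}. Part (1) says that no other step law has a worse exponent.

To our knowledge, Esseen's exponent had not been improved for general laws in dimensions $2$, $3$ and $4$. Our treatment of $p=4$ uses the endpoint case of the mean value estimate behind \cite{GZ}. For $p=2,3$ we do not determine the numerical value of the best uniform exponent, since by part (1) this amounts to solving the Gauss circle problem for ellipses and ellipsoids. The dimension is fixed throughout. For the different question of dependence on the dimension, see the recent papers \cite{Li,NSSU,Zh1,Zh2}.

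Part (1) is a case of a result on general convex bodies. We call a convex body \emph{regular} if it has $0$ in its interior and a $C^\infty$ boundary of positive Gaussian curvature. Let $\phi$ be the density of a standard normal vector $Z$ in $\R^p$. The first Edgeworth approximation of $S_n/\sqrt n$ has density
\[
\psi_n(x)=\phi(x)\Bigl(1+\frac1{6n^{3/2}}\sum_{k=1}^n\E\bigl[\ip{X_k}{x}^3-3\|X_k\|^2\ip{X_k}{x}\bigr]\Bigr).
\]
We put
\[
\Delta_n(K)=\sup_{r\ge0}\Bigl|\Pb\bigl(S_n/\sqrt n\in rK\bigr)-\int_{rK}\psi_n\,dx\Bigr|.
\]
If $K=-K$, then $\psi_n$ may be replaced by $\phi$ here.

\begin{trm}\label{main2}
Let $K\subset\R^p$ be regular and $0<\alpha\le1$. The following statements are equivalent.
\begin{itemize}
\item[(i)] $P_{K'}(\rho)=O(\rho^{p-2\alpha+\eps})$ for every $\eps>0$ and every affine image $K'$ of $K$ with $0$ in its interior.
\item[(ii)] For all $\beta$ and $\eps>0$ there is $C=C(K,\beta,\eps)$ such that \eqref{mom} implies $\Delta_n(K)\le Cn^{-\alpha+\eps}$ for all $n$.
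\item[(iii)] $\Delta_n(K)=O(n^{-\alpha+\eps})$ for every $\eps>0$ and every i.i.d.\ sequence with mean $0$, covariance $I_p$ and finitely many values.
\end{itemize}
\end{trm}

For every regular $K$ it is known that $P_K(\rho)=O(\rho^{\theta+\eps})$ with
\begin{equation}\label{known}
\theta=\frac{131}{208}\ \ (p=2),\qquad \theta=\frac{231}{158}\ \ (p=3),\qquad
\theta=p-2+\frac{p^2+3p+8}{p^3+p^2+5p+4}\ \ (p\ge4).
\end{equation}
The planar case is due to Huxley \cite{Hu} and the others to Guo \cite{Gu}. We therefore obtain the following improvement, in every dimension, of the rate $n^{-p/(p+1)}$ proved by Matthes \cite{Ma} for smooth convex bodies.

\begin{cor}\label{cor}
Let $K$ be regular and $\theta$ as in \eqref{known}. Then \eqref{mom} implies $\Delta_n(K)\le C(K,\beta,\eps)\,n^{-(p-\theta)/2+\eps}$.
\end{cor}

A second extension covers the matrix-valued walks considered in \cite{Vo,Gr}.

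\begin{trm}\label{main3}
Let $Q_1,\dots,Q_k$ be real quadratic forms on $\R^p$ such that every nontrivial linear combination has rank at least $4$. Then \eqref{mom} implies
\[
\sup_{x\in\R^k}\bigl|\Pb(Q_j(S_n)\le nx_j\ \text{for all }j)-\Pb(Q_j(Z)\le x_j\ \text{for all }j)\bigr|\le Cn^{-1+\eps},
\]
where $C$ depends only on the forms, $\beta$ and $\eps$.
\end{trm}

On the space of real $p\times q$ matrices $x$, a nontrivial combination of the entries $(x'x)_{ij}$, $i\le j$, has rank at least $p$. Consider a walk on this space whose i.i.d.\ centered steps have nonsingular covariance and a finite fourth moment. For $p\ge4$ and any $q$, the joint distribution function of $S_n'S_n/n$ thus converges at the rate $n^{-1+\eps}$. No radial symmetry is needed.

All these results come from Theorem \ref{structure}, which decomposes the law of an arbitrary sum into lattice distributions. Its proof starts from a known principle: slow growth of entropy makes the law of a random walk almost invariant under translation by a typical step. This goes back to Kaimanovich and Vershik \cite{KV}; see \cite{BDKY,Oz} for quantitative forms and \cite{CS} for related almost periodicity results. Almost invariance alone is much too rough here. We amplify it by multiplying the errors of about $\log n$ independent blocks. Grebennikov and Kwan \cite{GK} reduce Littlewood--Offord problems to lattice point counting. Their problems concern upper bounds for probabilities, whereas we have to preserve the cancellation in $P_K$.

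Section \ref{prelim} contains the tools. Subsection \ref{lat} fixes notation, and Subsection \ref{periods} constructs a lattice of almost periods. Subsections \ref{unif} and \ref{weights} show that lattice point estimates are automatically uniform and stable under smooth weights. Subsection \ref{weyl} treats quadratic exponential sums. In Section \ref{limit} we prove the structure theorem and deduce the results above.

\section{Preliminaries}\label{prelim}

Constants $c,C>0$ may change from line to line and may depend on all fixed parameters. We write $e(x)=\exp(2\pi ix)$ and $\widehat f(t)=\int e(-\ip tx)f(x)\,dx$. The vector $Z$ is independent of the steps.

\subsection{Lattices and discretized densities}\label{lat}

For $M\ge1$ let $\LL_M$ be the set of lattices $\Gamma=B\Z^p$ with $\|B\|,\|B^{-1}\|\le M$. Every point of $\R^p$ is within $M\sqrt p$ of such a lattice, and the nonzero vectors of the dual lattice $\Gamma^*$ have length at least $1/M$. For $y\in\R^p$ consider the signed Radon measure
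\[
D_{\Gamma+y}=\det\Gamma\sum_{x\in\Gamma+y}\delta_x-dx .
\]
For $f\in C_c^\infty(\R^p)$ and $N>p$, Poisson summation gives
\begin{equation}\label{poisson}
|D_{\Gamma+y}(f)|\le C(p,M,N)\max_{|a|=N}\|\partial^af\|_1 .
\end{equation}

Fix a probability density $\kappa$ in the Schwartz space with $\widehat\kappa(t)=0$ for $\|t\|\ge1$. Put
\[
\kappa_\sigma(x)=\sigma^{-p}\kappa(x/\sigma),\qquad
\kappa^\Gamma_\sigma=\det\Gamma\sum_{x\in\Gamma}\kappa_\sigma(x)\,\delta_x .
\]
The Fourier transform of $\kappa_\sigma^\Gamma$ is $\sum_{m\in\Gamma^*}\widehat\kappa(\sigma(t+m))$. Hence, for $\Gamma\in\LL_M$ and $\sigma\ge2M$,
\begin{equation}\label{low}
\widehat{\kappa_\sigma^\Gamma}(t)=\widehat{\kappa_\sigma}(t)\qquad\text{if }\|t\|\le1/(2M).
\end{equation}
In particular, $\kappa_\sigma^\Gamma$ is a probability measure. The decay of $\kappa$ gives $\int\|x\|\,d\kappa^\Gamma_\sigma\le C\sigma$.

\subsection{Almost periods of a sum}\label{periods}

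\begin{lmm}\label{entropy}
There are $M\ge1$ and $c>0$, depending only on $p$ and $\beta$, with the following property. Assume \eqref{mom}, let $\delta>0$, and let $\varrho$ be the density of $Y=X_1+\dots+X_m+\delta Z$. Then there is $\Gamma\in\LL_M$ such that
\[
\|\varrho-\varrho*\kappa_\sigma^\Gamma\|_1\le\frac12
\qquad\text{whenever}\qquad 2M\le\sigma\le c\sqrt{\frac m{\log(1+m/\delta^2)}} .
\]
\end{lmm}

\begin{proof}
Let $I$ denote mutual information. By independence and the chain rule, and since the normal law maximizes entropy for a given covariance,
\[
\sum_{i=1}^m I(X_i;Y)\le I(X_1,\dots,X_m;Y)\le\frac p2\log(1+m/\delta^2).
\]
Choose $i$ with $I(X_i;Y)\le\eta:=\frac p{2m}\log(1+m/\delta^2)$, and let $\varrho_i$ be the density of $Y-X_i$. The quantity $I(X_i;Y)$ is the expected relative entropy of $\varrho_i(\cdot-X_i)$ with respect to $\varrho$. Relative entropy dominates the squared Hellinger distance, so
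\[
\E\bigl\|\sqrt{\varrho_i(\cdot-X_i)}-\sqrt\varrho\bigr\|_2^2\le\eta .
\]
Let $W$ be the difference of two independent copies of $X_i$. The triangle inequality and translation invariance give $\E\|\sqrt{\varrho_i(\cdot-W)}-\sqrt{\varrho_i}\|_2^2\le4\eta$. Convolution with a probability measure does not increase the Hellinger distance. Therefore the function
\[
d(w)=\bigl\|\sqrt{\varrho(\cdot-w)}-\sqrt\varrho\bigr\|_2
\]
satisfies $\E\,d(W)^2\le4\eta$. Note that $d$ is even and subadditive.

Let $B$ be the matrix whose columns are independent copies $W_1,\dots,W_p$ of $W$. Then $\E(\det B)^2=2^pp!$, and Hadamard's inequality gives $\E(\det B)^4\le(16\beta)^p$. By the Paley--Zygmund inequality, $\Pb(|\det B|\ge1)\ge c(p,\beta)$. By Markov's inequality there is thus a realization with
\[
|\det B|\ge1,\qquad \|W_j\|\le C,\qquad d(W_j)\le C\sqrt\eta\qquad(j=1,\dots,p).
\]
For this realization $\Gamma=B\Z^p$ lies in $\LL_M$ with $M=M(p,\beta)$, and subadditivity gives $d(x)\le C\sqrt\eta\,\|x\|$ for all $x\in\Gamma$. Since $\|\varrho(\cdot-x)-\varrho\|_1\le2d(x)$ by the Cauchy--Schwarz inequality, we conclude that
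\[
\|\varrho-\varrho*\kappa_\sigma^\Gamma\|_1\le2\int d(x)\,d\kappa_\sigma^\Gamma(x)\le C\sigma\sqrt\eta .\qedhere
\]
\end{proof}

\subsection{Uniformity of lattice point estimates}\label{unif}

The lattice in Lemma \ref{entropy} depends on the number of steps, so we need estimates that are uniform over $\LL_M$. They follow from the individual ones, with an ineffective constant.

\begin{lmm}\label{baire}
Let $K$ be regular and $\theta\ge0$. Suppose that $P_{K'}(\rho)=O(\rho^\theta)$ for every affine image $K'$ of $K$ with $0$ in its interior. Then for every $M$ there is $C$ such that
\[
|D_{\Gamma+y}(\rho K)|\le C(1+\rho)^\theta\qquad(\Gamma\in\LL_M,\ y\in\R^p,\ \rho\ge0).
\]
\end{lmm}

\begin{proof}
The pairs $(A,a)$ with $A$ invertible and $0$ interior to $AK+a$ form an open set. By assumption it is the union over $N\in\mathbb N$ of its subsets
\[
\mathcal F_N=\{(A,a):\ |P_{AK+a}(\rho)|\le N\rho^\theta\text{ for all }\rho\ge1\}.
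\]
Each $\mathcal F_N$ is relatively closed. Indeed, the inequality passes to a limit $(A,a)$ for every $\rho$ such that the boundary of $\rho(AK+a)$ contains no lattice point. The countably many other $\rho$ follow by right continuity.

By Baire's theorem, some $\mathcal F_N$ contains a product $U_1\times U_2$ of closed balls of positive radii. For all large $\rho$ we have $\rho U_2+\Z^p=\R^p$, so the shifts $\rho a$, $a\in U_2$, represent every class modulo $\Z^p$. This proves the asserted bound for all lattices $\Gamma'=A^{-1}\Z^p$ with $A\in U_1$ and all $y$. (For bounded $\rho$ the bound is trivial.)

Let $A_0$ be the center of $U_1$ and let $\Gamma\in\LL_M$. Every column of $\lambda A_0^{-1}$ is within $M\sqrt p$ of a point of $\Gamma$. If the constant $\lambda$ is large in terms of $M$ and $U_1$, then $\Gamma$ therefore contains $\lambda\Gamma'$ for one of the lattices $\Gamma'$ above. Now $D_{\Gamma+y}$ is the average of $D_{\lambda\Gamma'+y+z}$ over the cosets $z\in\Gamma/\lambda\Gamma'$, and
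\[
D_{\lambda\Gamma'+y}(\rho K)=\lambda^pD_{\Gamma'+y/\lambda}(\rho K/\lambda).\qedhere
\]
\end{proof}

\subsection{Lattice points with weights}\label{weights}

The next lemma allows us to insert or remove a smooth weight. A small translation of $\rho K$ moves each part of the boundary by an amount that depends on its normal. Since the normal determines the boundary point, a superposition of translations can reproduce any weight.

\begin{lmm}\label{weight}
Let $K$ be regular, $M\ge1$ and $0<\eps<1$. Let $v$ be a smooth, positive, bounded Lipschitz function on $\R^p$. There are $C$ and $N$ with the following property. Suppose that $\Gamma\in\LL_M$, $\rho\ge2$ and $E\ge\rho^{p-2}$ satisfy
\begin{equation}\label{hyp}
\bigl|D_{\Gamma+y}\bigl(v(\cdot/\rho)\one_{tK}\bigr)\bigr|\le E\,(1+t/\rho)^p\qquad(y\in\R^p,\ t\ge0).
\end{equation}
Then for all smooth $\omega$ and all $y$,
\[
\bigl|D_{\Gamma+y}\bigl(\omega(\cdot/\rho)\one_{\rho K}\bigr)\bigr|\le CE\rho^\eps\|\omega\|_{C^N}.
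\]
\end{lmm}

\begin{proof}
We may assume that $\omega$ is supported in $2K$ and that $\|\omega\|_{C^N}\le1$, where $N$ is large in terms of $p$ and $\eps$. Let $g(x)=\min\{t\ge0:x\in tK\}$ and $s(x)=g(x)-\rho$. Write $D=D_{\Gamma+y}$.

We shall use two bounds, valid for $0<h\le\rho$. If $b$ is smooth and vanishes at infinity, then $b(s(x)/h)=-\int b'(t)\one_{\{g(x)\le\rho+ht\}}\,dt$. So \eqref{hyp} gives, for every $z$,
\begin{equation}\label{radial}
\bigl|D_{\Gamma+z}\bigl(v(\cdot/\rho)\,b(s/h)\bigr)\bigr|\le E\int|b'(t)|(2+|t|)^p\,dt .
\end{equation}
Moreover, $|D|(\{|s|\le t\})\le C(1+t)(\rho+t)^{p-1}$, and therefore
\begin{equation}\label{shell}
\int(1+|s|/h)^{-2p}\,d|D|\le C(1+h)\rho^{p-1}.
\end{equation}

Choose $k$ on $\R$ with $\widehat k\in C_c^\infty$ and $\widehat k=1$ near $0$. Put $H(t)=\int_t^\infty k$ and $\zeta(t)=H(2t)-H(t)$. Then $\widehat\zeta\in C_c^\infty(\R\setminus\{0\})$. Let $h_j=2^{-j}\rho^{\eps/3}$, and let $J=O(\log\rho)$ be the first index with $h_J\le1/\rho$. We have
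\begin{equation}\label{dyadic}
\one_{\rho K}=H(s/h_0)+\sum_{j=0}^{J-1}\zeta(s/h_j)+\bigl[\one_{\{s\le0\}}-H(s/h_J)\bigr].
\end{equation}
We multiply by $\omega(\cdot/\rho)$ and apply $D$ to each term.

\emph{The first term.} On $\frac12\rho K$ the function $H(s/h_0)$ differs from $1$ by $O(\rho^{-p})$. Using a smooth cutoff at scale $\rho$, we may replace it by $1$ near the origin at a cost $O(1)$. The product with $\omega(\cdot/\rho)$ is then smooth and supported in $2\rho K$, and its derivatives of order $N$ are $O(h_0^{-N})$. By \eqref{poisson} its contribution is $O(\rho^ph_0^{-N})=O(1)$.

\emph{The last term.} Its product with $\omega(\cdot/\rho)$ is bounded in modulus by $Cf$, where $f=v(\cdot/\rho)\,b(s/h_J)$ and $b(t)=(1+t^2)^{-p}$. By \eqref{radial},
\[
|D|(f)=D(f)+2\int f\,dx\le CE+Ch_J\rho^{p-1}\le CE .
\]

\emph{The middle terms.} The Gauss map of $\partial K$ is a diffeomorphism onto the sphere, so $\nabla g$ embeds $\partial K$ in $\R^p$. Hence there is a smooth $\Omega$, supported in a fixed ball, with $\|\Omega\|_{C^N}\le C$ and
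\[
\omega(x)=v(x)\,\Omega(\nabla g(x))\qquad(x\in\partial K).
\]
For $u\in\R^p$ and $t\in\R$ define
\[
\Psi(u,t)=\int\widehat\zeta(\tau)\,|\tau|^p\,\widehat\Omega(\tau u)\,e(\tau t)\,d\tau .
\]
Here $\tau$ stays in a compact set not containing $0$. Integration by parts and Fourier inversion give, respectively,
\begin{gather}
|\Psi(u,t)|+|\partial_t\Psi(u,t)|\le C(1+\|u\|+|t|)^{-3p-3},\label{decay}\\
\Omega(\xi)\,\zeta(t)=\int\Psi(u,t+\ip u\xi)\,du.\label{plane}
\end{gather}
For $h=h_j$ put
\[
f_h(x)=\int v\Bigl(\frac{x+hu}\rho\Bigr)\,\Psi\Bigl(u,\frac{s(x+hu)}h\Bigr)\,du .
\]
For fixed $u$ we apply \eqref{radial} with $z=y+hu$ and $b=\Psi(u,\cdot)$. Integrating in $u$ and using \eqref{decay}, we get $|D(f_h)|\le CE$.

We claim that
\begin{equation}\label{approx}
\bigl|\omega(x/\rho)\,\zeta(s(x)/h)-f_h(x)\bigr|\le C\,\frac h\rho\,(1+|s(x)|/h)^{-2p}.
\end{equation}
By continuity we may take $x\ne0$. The point $x/\rho$ is within $C|s(x)|/\rho$ of $x/g(x)\in\partial K$, and $\nabla g$ is homogeneous of degree $0$. Hence
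\[
\bigl|\omega(x/\rho)-v(x/\rho)\,\Omega(\nabla g(x))\bigr|\le C|s(x)|/\rho .
\]
By \eqref{plane}, up to an admissible error the first term in \eqref{approx} therefore equals
\[
\int v(x/\rho)\,\Psi\bigl(u,s(x)/h+\ip u{\nabla g(x)}\bigr)\,du .
\]
Replacing $v(x/\rho)$ by $v((x+hu)/\rho)$ changes this factor by at most $Ch\|u\|/\rho$. It remains to account for the difference
\[
R=\frac{s(x+hu)-s(x)}h-\ip u{\nabla g(x)}
\]
in the argument of $\Psi$. We have $|R|\le C\min(\|u\|,h\|u\|^2/\|x\|)$. We use the second bound if $g(x)\ge\rho/2$, and the first otherwise, in which case $|s(x)|\ge\rho/2$. In both cases
\[
|R|\le C\,\frac h\rho\,(1+\|u\|)^2(1+|s(x)|/h).
\]
All the arguments of $\Psi(u,\cdot)$ involved lie within $C\|u\|$ of $s(x)/h$. The mean value theorem and \eqref{decay} now give \eqref{approx}.

By \eqref{shell} and \eqref{approx}, the $j$-th middle term contributes at most $CE+Ch_j(1+h_j)\rho^{p-2}$. The sum over $j$ is at most $CE\rho^\eps$.
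\end{proof}

\subsection{Quadratic exponential sums}\label{weyl}

This subsection is needed only for Theorem \ref{main3} and Theorem \ref{main1}(3). The argument follows \cite{BGHM,GZ}.

Let $SL_2(\R)$ act on $\R^s\times\R^s=\R^2\otimes\R^s$, and let $\nu(\Lambda)$ be the number of points of a lattice $\Lambda\subset\R^{2s}$ in the unit ball. We use the following theorem of G\"otze and Margulis \cite{BGHM}, which is also quoted in \cite{GZ}. If $\gamma s>2$, then for every unimodular $\Lambda$ and every $g\in SL_2(\R)$,
\begin{equation}\label{GM}
\int_{SO_2}\nu(gk\Lambda)^\gamma\,dk\le C(s,\gamma)\,\|g\|^{\gamma s-2}\,\nu(\Lambda)^\gamma .
\end{equation}
There it is stated for the largest reciprocal covolume of a sublattice of any rank, which is comparable to $\nu$ by Minkowski's second theorem. A ball of radius $R\ge1$ contains at most $CR^{2s}\nu(\Lambda)$ points of $\Lambda$. Thus a bounded linear map with bounded inverse changes $\nu$ only by a bounded factor.

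\begin{lmm}\label{theta}
Let $\mathcal W$ be a bounded subset of the Schwartz space of $\R^s$, and let $G$ be a symmetric $s\times s$ matrix with $\|G\|,\|G^{-1}\|\le M$. For $\sigma\ge1$ put
\[
\Theta(t)=\sup_{w\in\mathcal W,\ l\in\R^s}\Bigl|\sigma^{-s}\sum_{k\in\Z^s}w(k/\sigma)\,e\bigl(t\ip k{Gk}+\ip lk\bigr)\Bigr| .
\]
If $r\ge1$, $rs\ge4$, $\eps>0$ and $0<t_0\le1$, then
\[
\Bigl(\frac1{t_0}\int_{t_0}^{2t_0}\Theta(t)^r\,dt\Bigr)^{1/r}
\le C\sigma^{-s/2+\eps}\bigl((\sigma t_0)^{s/2-2/r}+(\sigma t_0)^{-s/2}\bigr),
\]
with $C=C(\mathcal W,M,s,r,\eps)$.
\end{lmm}

\begin{proof}
Let $\Lambda=2G\Z^s\times\Z^s$, $a_\sigma(x,m)=(x/\sigma,\sigma m)$ and $u_t(x,m)=(x,m+tx)$. We expand the squared modulus of the sum, fix the difference $h$ of the two indices, and apply Poisson summation in the remaining index. This gives
\begin{equation}\label{diff}
\Theta(t)^2\le C\sigma^{-s}\sum_{h,m\in\Z^s}\bigl(1+\|h\|/\sigma+\sigma\|m+2tGh\|\bigr)^{-2s-1}
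\le C\sigma^{-s}\nu(a_\sigma u_t\Lambda).
\end{equation}

Suppose first that $\sigma t_0\le1$, and let $t\in[t_0,2t_0]$. If $a_\sigma u_t(x,m)$ lies in the unit ball, then $\|m\|\le3$ and $\|x+m/t\|\le1/(\sigma t)$. Hence
\begin{equation}\label{small}
\nu(a_\sigma u_t\Lambda)\le C(\sigma t_0)^{-s},
\end{equation}
which proves the lemma in this case.

Now let $\lambda=\sigma t_0>1$. Cover $[t_0,2t_0]$ by at most $2/t_0$ intervals $[t_1,t_1+t_0^2]$ with $t_1\in[t_0,2t_0]$. For $0\le\tau\le1$,
\[
a_\sigma u_{t_1+t_0^2\tau}\Lambda=a_\lambda u_\tau\Lambda_1,\qquad \Lambda_1=a_{1/t_0}u_{t_1}\Lambda .
\]
We have $\nu(\Lambda_1)\le C$ by \eqref{small} with $\sigma=1/t_0$, and the covolume of $\Lambda_1$ is bounded above and below. Write $u_\tau=b_\tau k_\tau$, where $k_\tau$ is the rotation by $\arctan\tau$ and $b_\tau$ is upper triangular. The matrices $a_\lambda b_\tau a_\lambda^{-1}$ are bounded, so \eqref{GM} yields
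\[
\int_0^1\nu(a_\lambda u_\tau\Lambda_1)^\gamma\,d\tau\le C\lambda^{\gamma s-2}\qquad(\gamma s>2).
\]
Take $\gamma$ slightly larger than $r/2$, and use H\"older's inequality and \eqref{diff}.
\end{proof}

\section{Limit theorems for convex bodies and quadratic forms}\label{limit}

We assume \eqref{mom} throughout. The central result of this section concerns the law of $S_n$ itself and involves no particular class of sets.

\begin{trm}\label{structure}
Let $A\ge1$ and let $M=M(p,\beta)$ be as in Lemma \ref{entropy}. There are $c>0$ and $n_0$, depending only on $p,\beta,A$, such that the following holds for $n\ge n_0$. With
\[
\sigma=\frac{c\sqrt n}{\log n},\qquad J=\lceil A\log_2n\rceil,
\]
the density of $S_n+n^{-A}Z$ can be written as
\begin{equation}\label{decomp}
h_0+\sum_{j=1}^J\kappa_\sigma^{\Gamma_j}*h_j,
\end{equation}
where $\Gamma_j\in\LL_M$, $\|h_j\|_1\le2^{1-j}$ for $j\ge1$, and $\|h_0\|_1\le n^{-A}$.
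\end{trm}

\begin{proof}
Split the steps into $J$ blocks, each containing at least $n/(2J)$ of them. To each block sum add an independent copy of $n^{-A}J^{-1/2}Z$, and call the resulting densities $\varrho_1,\dots,\varrho_J$. For small $c$ and large $n$, Lemma \ref{entropy} provides $\Gamma_j\in\LL_M$ such that
\[
d_j=\varrho_j-\varrho_j*\kappa_\sigma^{\Gamma_j}\qquad\text{satisfies}\qquad\|d_j\|_1\le\tfrac12 .
\]
The density of $S_n+n^{-A}Z$ is $\varrho_1*\dots*\varrho_J$. Replacing $\varrho_j$ by $d_j$ one factor at a time, we obtain \eqref{decomp} with
\[
h_j=d_1*\dots*d_{j-1}*\varrho_j*\dots*\varrho_J,\qquad h_0=d_1*\dots*d_J .
\]
The bounds follow because the $L^1$ norm is submultiplicative under convolution.
\end{proof}

The remaining work has two steps. We first turn \eqref{decomp} into a bound for general test functions. We then apply this bound to quadratic phases and to indicators of convex bodies.

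From now on $A=p+2$ and $n$ is large. We set
\[
\widetilde S_n=S_n+n^{-A}Z,\qquad L=\sqrt n\log n,\qquad \widetilde\psi_n(x)=n^{-p/2}\psi_n(x/\sqrt n).
\]
We use two standard consequences of \eqref{mom}. The Fuk--Nagaev inequality \cite{Na} gives
\begin{equation}\label{tail}
\Pb(\|S_n\|>L)\le CnL^{-4}+Ce^{-cL^2/n}\le C/n .
\end{equation}
Taylor expansion of the logarithms of the characteristic functions (see \cite[Section 8]{BR}) gives, for a small $c_0=c_0(p,\beta)\le1/(2M)$,
\begin{equation}\label{edge}
\bigl|\E\,e(-\ip t{S_n})-\widehat{\widetilde\psi_n}(t)\bigr|\le C\bigl(n\|t\|^4+n^2\|t\|^6\bigr)e^{-cn\|t\|^2}\qquad(\|t\|\le c_0).
\end{equation}

\begin{pro}\label{transfer}
Fix $b\ge1$. For every Borel function $f$ with $|f|\le1$ which vanishes for $\|x\|>bL$,
\[
\Bigl|\E f(\widetilde S_n)-\int f\,\widetilde\psi_n\,dx\Bigr|
\le C\,\frac{(\log n)^{p/2}}n+\sum_{j=1}^J2^{1-j}\sup_y\bigl|D_{\Gamma_j+y}\bigl(\kappa_\sigma(\cdot-y)f\bigr)\bigr| .
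\]
\end{pro}

\begin{proof}
Let $\varrho$ be the density of $\widetilde S_n$, and put $\varrho_0=\sum_{j\ge1}\kappa_\sigma*h_j$. By \eqref{decomp},
\[
\int f\,(\varrho-\varrho_0)\,dx=\int fh_0\,dx+\sum_{j=1}^J\int h_j(y)\,D_{\Gamma_j+y}\bigl(\kappa_\sigma(\cdot-y)f\bigr)\,dy .
\]
It remains to compare $\varrho_0$ with $\widetilde\psi_n$. By \eqref{low}, for $\|t\|\le c_0$,
\[
\widehat{\varrho_0}(t)=\widehat\varrho(t)-\widehat{h_0}(t)=\E\,e(-\ip t{S_n})+O(n^{-A}).
\]
On $\{\|t\|>c_0\}$ the function $\widehat{\varrho_0}$ vanishes, and the Fourier transform of $\widetilde\psi_n$ has exponentially small $L^2$ norm. Plancherel's theorem and \eqref{edge} give $\|\varrho_0-\widetilde\psi_n\|_2\le Cn^{-1-p/4}$. Since $\|f\|_2\le CL^{p/2}$, the assertion follows.
\end{proof}

For a symmetric matrix $T$ we write
\[
\delta_T(t)=\E\,e\bigl(t\ip{S_n}{TS_n}\bigr)-\E\,e\bigl(tn\ip Z{TZ}\bigr).
\]

\begin{pro}\label{char}
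Let $\mathcal T$ be a compact set of symmetric $p\times p$ matrices of rank at least $s$. Let $r\ge1$, $rs\ge4$ and $0<\eps<1/2$. Uniformly in $T\in\mathcal T$:
\begin{itemize}
\item[(a)] $|\delta_T(t)|\le Cn^{-1+\eps}$ for $|t|\le n^{-1/2-\eps}$.
\item[(b)] For $n^{-1/2-\eps}\le t_0\le1$,
\[
\Bigl(\frac1{t_0}\int_{t_0}^{2t_0}|\delta_T(t)|^r\,dt\Bigr)^{1/r}
\le Cn^{(s+1)\eps}\bigl(n^{-1}+n^{-s/4}(t_0\sqrt n)^{s/2-2/r}\bigr).
\]
\end{itemize}
\end{pro}

\begin{proof}
Let $\chi:\R^p\to[0,1]$ be smooth and even, equal to $1$ for $\|x\|\le1$ and to $0$ for $\|x\|\ge2$. For $|t|\le2$ put $f(x)=\chi(x/L)\,e(t\ip x{Tx})$. This function is even, so the odd part of $\widetilde\psi_n$ does not contribute to its integral. Its Lipschitz constant is $O(L)$. Together with \eqref{tail}, this gives
\[
\delta_T(t)=\E f(\widetilde S_n)-\int f\,\widetilde\psi_n\,dx+O(1/n).
\]
The lattices $\Gamma_j$ do not depend on $t$. By Proposition \ref{transfer} and Minkowski's inequality, it suffices to prove (a) and (b) for
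\[
\sup_y\bigl|D_{\Gamma+y}\bigl(\kappa_\sigma(\cdot-y)f\bigr)\bigr|
\]
in place of $|\delta_T(t)|$, uniformly in $\Gamma\in\LL_M$.

In case (a), the derivatives of order $N$ of $\kappa_\sigma(\cdot-y)f$ have $L^1$ norm $O(n^{-N\eps/2})$. So \eqref{poisson} with a large $N$ gives the claim.

In case (b) we bound the integral and the sum separately. They are
\[
\int w(x)\,e\bigl(t\ip{\sigma x+y}{T(\sigma x+y)}\bigr)\,dx,\qquad
\frac{\det\Gamma}{\sigma^p}\sum_{x\in\Gamma}w(x/\sigma)\,e\bigl(t\ip{x+y}{T(x+y)}\bigr),
\]
where $w(x)=\kappa(x)\chi((\sigma x+y)/L)$ stays in a bounded subset of the Schwartz space. By compactness, $T$ has orthonormal eigenvectors $v_1,\dots,v_s$ with eigenvalues of modulus at least $c$. Integrate first over their span. Parseval's formula and the Fresnel integral bound the integral by $C(t\sigma^2)^{-s/2}$.

For the sum, choose points of $\Gamma$ within $M\sqrt p$ of $\lambda v_1,\dots,\lambda v_s$, and take them as the columns of a $p\times s$ matrix $B$. If $\lambda$ is a large constant, then $B$, $G=B'TB$ and $G^{-1}$ are bounded. The sum is unchanged when $x$ is replaced by $x+Bk$ with $k\in\Z^s$. We average over $k$ with probabilities proportional to $e^{-\|k\|^2/\sigma^2}$ and sum over $k$ first. For fixed $x$ this is a sum of the kind considered in Lemma \ref{theta}, with weight
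\[
z\longmapsto e^{-\|z\|^2}w(x/\sigma+Bz).
\]
Each Schwartz seminorm of this weight is $O((1+\|x\|/\sigma)^{-p-1})$. Summing over $x$, we find that the lattice sum is at most $C\Theta(t)$, uniformly in $y$.

Lemma \ref{theta} now gives (b), because $\sigma=c\sqrt n/\log n$ and $t_0\sqrt n\ge n^{-\eps}$.
\end{proof}

In the proofs below $\eps>0$ is small and arbitrary, so a bound with a factor $n^{C\eps}$ suffices, provided this $C$ does not depend on $\eps$.

\begin{proof}[Proof of Theorem \ref{main2}]
The implication (ii)$\Rightarrow$(iii) is obvious.

\emph{(i)$\Rightarrow$(ii).} Let $\theta=p-2\alpha+\eps\in[p-2,p]$. Choose a constant $b_0$ such that $b_0K$ contains the ball of radius $2$. Let $2\le\rho\le b_0L$ and $\Gamma\in\LL_M$. By Lemma \ref{baire}, the hypothesis of Lemma \ref{weight} holds with $v=1$ and $E=C\rho^\theta$. We apply that lemma to $\omega(x)=\kappa((\rho x-y)/\sigma)$, for which $\|\omega\|_{C^N}\le C(\log n)^{2N}$. It gives
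\[
\bigl|D_{\Gamma+y}\bigl(\kappa_\sigma(\cdot-y)\one_{\rho K}\bigr)\bigr|
\le C\sigma^{-p}\rho^{\theta+\eps}(\log n)^{2N}\le Cn^{-\alpha+2\eps}.
\]
For $\rho\le2$ the left side is $O(\sigma^{-p})$, and the same final bound holds. Proposition \ref{transfer} thus yields
\[
\Bigl|\Pb(\widetilde S_n\in\rho K)-\int_{\rho K}\widetilde\psi_n\,dx\Bigr|\le Cn^{-\alpha+2\eps}
\]
for $\rho\le b_0L$. For larger $\rho$ both terms equal $1+O(1/n)$, by \eqref{tail} and the decay of $\psi_n$.

It remains to remove the noise. Outside an event of probability $O(1/n)$, the gauge function $g$ of $K$ satisfies $|g(\widetilde S_n)-g(S_n)|\le1/n$. The function $\rho\mapsto\int_{\rho K}\widetilde\psi_n\,dx$ is Lipschitz, uniformly in $n$. Hence $\widetilde S_n$ may be replaced by $S_n$.

\emph{(iii)$\Rightarrow$(i).} It suffices to show that, for each fixed lattice $\Gamma$,
\begin{equation}\label{goal}
\sup_z|D_{\Gamma+z}(\rho K)|=O(\rho^{p-2\alpha+3\eps}).
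\end{equation}
This statement is unchanged if $\Gamma$ is multiplied by a scalar, so we may take $\Gamma$ as fine as we wish.

We first construct a family of step laws. Let $m(x)$ be the vector of all monomials of degrees $1$, $2$ and $3$. The point $\E\,m(Z)$ is interior to the convex hull of $m(\R^p)$, since a nonzero nonnegative polynomial has positive Gaussian mean. It is therefore interior to the convex hull of $m(V)$ for some finite set $V$, and this persists under small perturbations of $V$. As $\Gamma$ is fine, we can take $V\subset\Gamma$, and we enlarge $V$ to contain $0$ and a basis of $\Gamma$.

An interior point is a convex combination with all weights positive, and the linear system for these weights has full row rank. Hence, for $y$ in a closed ball $U$ about $0$, there are laws $\mu_y$ on $V+y$ whose weights are positive and continuous in $y$, and whose moments up to order $3$ are those of $Z$.

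For steps with law $\mu_y$ we have $\psi_n=\phi$. Outside any fixed neighborhood of $0$ in $\R^p/\Gamma^*$, we have $|\widehat{\mu_y}|\le1-c$ uniformly in $y\in U$. Fourier inversion and \eqref{edge} give
\begin{equation}\label{llt}
\Pb(S_n=x)=\det\Gamma\;n^{-p/2}\phi(x/\sqrt n)+O(n^{-p/2-1}),
\end{equation}
uniformly in $y\in U$ and $x\in\Gamma+ny$.

By (iii), $U$ is the union over $N\in\mathbb N$ of the sets of those $y$ for which $\Delta_n(K)\le Nn^{-\alpha+\eps}$ for all $n$. These sets are closed, since the uniform distance between distribution functions is lower semicontinuous under weak convergence. By Baire's theorem one of them contains a ball $U'$. For all large $n$ we have $nU'+\Gamma=\R^p$. Summing \eqref{llt} over $tK$, we obtain for $\rho=\sqrt n$
\[
\bigl|D_{\Gamma+z}\bigl(\phi(\cdot/\rho)\one_{tK}\bigr)\bigr|\le C\rho^{p-2\alpha+2\eps}(1+t/\rho)^p\qquad(z\in\R^p,\ t\ge0).
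\]
Lemma \ref{weight} with $v=\phi$ and $\omega=1$ gives \eqref{goal} along $\rho=\sqrt n$. Between $\sqrt n$ and $\sqrt{n+1}$ the number of lattice points is monotone, and the volume changes by $O(\rho^{p-2})$. So \eqref{goal} holds for all $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $Y=(Q_j(S_n))_j$ and $Y^*=(nQ_j(Z))_j$. By Markov's inequality, both lie in $[-n^2,n^2]^k$ with probability $1-O(1/n)$. It therefore suffices to compare their probabilities for boxes in this cube.

Each $Q_j(Z)$ has an integrable characteristic function and hence a bounded density. Moving the faces of a box by $O(n^\eps)$ thus changes its probability under $Y^*$ by $O(n^{-1+\eps})$. Approximating from inside and outside, we need only estimate $\E f(Y)-\E f(Y^*)$, where $f$ is the indicator of a box with sides $O(n^2)$, convolved with a smooth compactly supported probability density of scale $n^\eps$. For every $N$,
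\[
|\widehat f(\tau)|\le C\,m(\tau)\,(1+n^\eps\|\tau\|)^{-N},\qquad m(\tau)=\prod_{j=1}^k\min(n^2,|\tau_j|^{-1}).
\]
In the Fourier inversion formula, the range $\|\tau\|\ge1$ contributes $O(1/n)$.

For $\|\tau\|\le1$ write $\tau=t\xi$ with $\|\xi\|=1$, and let $T(\xi)$ be the matrix of $\sum_j\xi_jQ_j$. These matrices form a compact set and have rank at least $4$. We apply Proposition \ref{char} with $s=4$ and $r=1$. It bounds $|\delta_{T(\xi)}(t)|$ by $Cn^{-1+5\eps}$, pointwise for $t\le n^{-1/2-\eps}$ and on average over each of the remaining intervals $[t_0,2t_0]$. On such an interval $t^{k-1}m(t\xi)$ varies by a bounded factor. Integration in polar coordinates gives
\[
|\E f(Y)-\E f(Y^*)|\le\frac Cn+Cn^{-1+5\eps}\int_{\|\tau\|\le2}m(\tau)\,d\tau\le Cn^{-1+5\eps}(\log n)^k .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $K$ be the unit ball, so that $\Delta_n(K)=\sup_x|F_n(x)-\Phi_p(x)|$. For an integer $m$, the number of points of $\Z^p$ in $\rho K$ is constant on $\sqrt m\le\rho<\sqrt{m+1}$. This shows that $\theta_p\ge p-2$. Trivially $\theta_p\le p-1$. For steps uniform on $\{-1,1\}^p$, the function $F_n$ is constant on the intervals $[m/n,(m+1)/n)$. Hence no exponent larger than $1$ is possible, either uniformly or in quadratic mean.

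Part (1) now follows from Theorem \ref{main2}. Part (2) is Corollary \ref{cor} for $p=2,3$, and Theorem \ref{main3} with $k=1$ for $p\ge4$.

For the upper bound in (3) we may assume $p\in\{2,3\}$. Put $\ell=n^{1+\eps}$. Let $f$ be the convolution of $\one_{[0,2\ell]}$ with a fixed smooth probability density rescaled to have support in $[-n^\eps,n^\eps]$. Set
\[
V(u)=\E f(u-\|S_n\|^2)-\E f(u-n\|Z\|^2).
\]
For $0\le u\le\ell$ and $x\ge0$ we have $f(u-n^\eps-x)\le\one_{\{x\le u\}}\le f(u+n^\eps-x)$. Since $\Phi_p$ has a bounded density, it follows that
\[
|F_n(u/n)-\Phi_p(u/n)|\le|V(u-n^\eps)|+|V(u+n^\eps)|+Cn^{-1+\eps}\qquad(0\le u\le\ell).
\]
Moreover, $1-\Phi_p(n^\eps)=O(n^{-2})$. By Plancherel's theorem,
\[
\int|F_n-\Phi_p|^2\,d\Phi_p\le Cn^{-2+2\eps}+\frac Cn\int_0^\infty\frac{\min(\ell,1/t)^2}{(1+n^\eps t)^N}\,|\delta_{I_p}(t)|^2\,dt .
\]
For large $N$ the range $t\ge1$ contributes $O(n^{-2})$. By Proposition \ref{char}(a), the range $t\le n^{-1/2-\eps}$ contributes $O(n^{-2+3\eps})$. By part (b) with $s=p$ and $r=2$, each of the remaining $O(\log n)$ intervals $[t_0,2t_0]$ contributes at most
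\[
Cn^{8\eps}\bigl(n^{-3}t_0^{-1}+n^{-2}t_0^{\,p-3}\bigr).
\]
The total is $O(n^{-3/2+10\eps})$ for $p=2$ and $O(n^{-2+10\eps})$ for $p=3$, as required.

It remains to show that the exponent $3/4$ is optimal for $p=2$. Let
\[
R(x)=\#\{k\in\Z^2:\|k\|^2\le x\}-\pi x\quad(x\ge0),\qquad R(x)=0\quad(x<0).
\]
Cram\'er \cite{Cr} proved that $\int_0^XR(x)^2\,dx\sim cX^{3/2}$ with $c>0$. Take steps uniform on $\{-1,1\}^2$ and let $n$ be even. The local limit theorem \eqref{llt} with $\Gamma=2\Z^2$ gives, for $0\le x\le1$,
\[
F_n(x)-\Phi_2(x)=\frac2{\pi n}\,G_n(x)+O(1/n),\qquad G_n(x)=\int_{[0,x]}e^{-u/2}\,dR(nu/4).
\]
Integration by parts shows that
\[
R(nx/4)=e^{x/2}G_n(x)-\frac12\int_0^xe^{u/2}G_n(u)\,du .
\]
Hence $\|G_n\|_{L^2[0,1]}\ge cn^{1/4}$, and $\|F_n-\Phi_2\|_{L^2[0,1]}\ge cn^{-3/4}$ for all large even $n$. The density of $\Phi_2$ is bounded below on $[0,1]$, which completes the proof.
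\end{proof}

\end{document}
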